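# The Buser–Sarnak systole bound holds in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large genus $g$ carries a closed hyperbolic surface with systole greater than $\frac43\log g$. The coefficient $\frac43$ was previously known only along sparse sequences of genera, and the best coefficient known in all genera was $1$. We deduce that every genus carries a surface with at least $cg^{4/3}/\log g$ systoles. We also determine the maximal systole in signature $(g,n)$ up to an additive $o(1)$ when $g^{2/3}=o(n)$ and $n=o(g)$.

## 1. Introduction

Hyperbolic surfaces are connected, oriented, complete and of finite area. The *systole* is the length of a shortest closed geodesic, and such a geodesic is also called a systole. Let $\operatorname{sys}(g,n)$ be the maximal systole in genus $g$ with $n$ cusps, and put $\operatorname{sys}(g)=\operatorname{sys}(g,0)$. Let $\operatorname{Kiss}(g)$ be the maximal number of unoriented systoles on a closed hyperbolic surface of genus $g$. All implied constants are absolute.

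An area argument gives $\operatorname{sys}(g)\le2\log g+O(1)$. Brooks [6] and Buser–Sarnak [8] proved $\operatorname{sys}(g)\ge\frac43\log g-O(1)$ along a sparse sequence of genera. Katz–Schaps–Vishne [12] obtained $\operatorname{sys}(g)\ge\frac43\log g$ along a sequence of Hurwitz surfaces. It has been open whether the coefficient $\frac43$ can be reached in all genera. The known bounds were:

| Authors | Lower bound for all large $g$ |
|---|---|
| Katz–Sabourau [11] | $(\frac{19}{120}-o(1))\log g$ |
| Liu–Petri [13] | $(\frac29-o(1))\log g$ |
| Cai [9] (2026) | $\log g-12\log\log g$ |

**Theorem 1.** *As $g\to\infty$ through all integers,*
$$\operatorname{sys}(g)\ \ge\ \tfrac43\log g+\tfrac43\log\tfrac43-o(1).$$
*In particular, $\operatorname{sys}(g)>\frac43\log g$ for every sufficiently large $g$.*

Schmutz Schaller [17] proved $\operatorname{Kiss}(g)\ge g^{4/3-\varepsilon}$ along a sequence of genera, and Parlier [15] proved $\operatorname{Kiss}(g)\ll g^2/\log g$. See [3] for a recent account. We know of no earlier superlinear lower bound valid in all genera.

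**Theorem 2.** *There is $c>0$ such that $\operatorname{Kiss}(g)\ge c\,g^{4/3}/\log g$ for every $g\ge2$.*

For surfaces with cusps, Balacheff–Makover–Parlier [4] proved $\operatorname{sys}(g,n)\ge U\log\frac g{n+1}$ for some $U>0$. Schmutz [16] proved, for $g,n\ge2$,
$$\operatorname{sys}(g,n)\le4\operatorname{arccosh}\frac{6g-6+3n}{n}.\tag{1}$$

**Theorem 3.** *(a) There is $C$ such that for all $g\ge2$ and $n\ge1$,*
$$\operatorname{sys}(g,n)\ge\min\{\tfrac43\log g,\ 4\log(g/n)\}-C.$$
*(b) If $n/g^{2/3}\to\infty$ and $n/g\to0$, then $\operatorname{sys}(g,n)=4\log(12g/n)+o(1)$.*

Schmutz Schaller conjectured that $\operatorname{sys}(g)\le\frac43\log g+O(1)$ and $\operatorname{Kiss}(g)\ll g^{4/3}$ (see [15, 18]). Our results show that these bounds would be sharp in every genus, the first up to an additive constant and the second up to a factor $\log g$. We do not prove these upper bounds, nor that $\operatorname{sys}(g)/\log g$ converges.

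**Method and credit.** The main geometric idea comes from [4]. One modifies a surface at points of a maximal separated set, bounds lengths in the old metric, and uses the Schwarz lemma to see that uniformization can only increase them. In [4] the points become cusps. Here they become necks joining two surfaces.

Katz–Sabourau [11] attach similar necks to a single arithmetic surface. They must then bridge the gap to the next arithmetic genus, which requires so many necks that the systole drops. We show that about $g^{1/3}/\log^2g$ necks between two *different* surfaces cost nothing in systole. A Waring–Goldbach theorem then brings the total genus of nine arithmetic surfaces within that distance of $g$. Combining arithmetic surfaces through additive number theory goes back to the treatment of Jacobians in [8].

## 2. Gluing without loss of systole

We use Ahlfors' form of the Schwarz lemma [1].

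**Ahlfors' lemma.** *Let $Z$ be a Riemann surface with complete hyperbolic metric $\rho_Z$, and let $\rho$ be a continuous conformal metric on $Z$. Suppose that near each $z\in Z$ there is a smooth conformal metric of curvature at most $-1$ that is at most $\rho$ and equals $\rho$ at $z$. Then $\rho\le\rho_Z$.*

A loop is *essential* if it is homotopic neither to a point nor into a cusp. Fix $L\ge30$ and put $r=\operatorname{arcsinh}(L/2\pi)$. A hyperbolic disc of radius $r$ has circumference $L$, and
$$2r\le L/2,\qquad e^r\le L.\tag{2}$$

A *hole* in a hyperbolic surface is an open disc of radius $r$, or an open cusp neighbourhood bounded by a horocycle of length $L$. Holes lift to discs or horoballs in $\mathbb H^2$. The *separation* of a finite family of holes is the infimum of the distances between distinct lifts, including distinct lifts of the same hole. If the separation is positive, the holes are embedded and have disjoint closures.

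**Lemma 4.** *For $i=1,2$, let $M_i$ have genus $g_i$, systole at least $L$, and a family of $m\ge1$ holes with separation $\delta_i>0$. Assume that $\delta_1+\delta_2\ge L$ and that each $M_i$ satisfies one of the following:*

1. *$M_i$ is closed and $\delta_i\ge L/2$;*
2. *all holes of $M_i$ are cusp neighbourhoods.*

*Then there is a hyperbolic surface of genus $g_1+g_2+m-1$ and systole at least $L$, whose cusps are the cusps of $M_1$ and $M_2$ not used as holes.*

*Proof.* Let $Y_i$ be $M_i$ with its holes removed. Around each boundary curve of $Y_i$, choose a holomorphic coordinate $w=s+\sqrt{-1}\,\theta$ on $M_i$, with $\theta\in\mathbb R/2\pi\mathbb Z$, in which $Y_i=\{s\ge0\}$ and the metric is $f_i(s)|dw|$. Since $2\pi f_i(s)$ is the length of a parallel circle or horocycle, $f_i$ is increasing and $f_i(0)=L/2\pi$.

Match the boundary curves of $Y_1$ with those of $Y_2$ and glue by $w\mapsto-w$. Call the glued curves *seams*. We obtain a Riemann surface $Z$ of the required type with a complete continuous conformal metric $\rho$. This metric is hyperbolic away from the seams. Near a seam,
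$$\rho=\max\{f_1(s),f_2(-s)\}\,|dw|,$$
which is the maximum of two hyperbolic metrics. Ahlfors' lemma gives $\rho\le\rho_Z$. So it suffices to show that every essential loop has $\rho$-length at least $L$.

Every essential loop meets a fixed compact subset of $Z$. By Arzelà–Ascoli, each essential free homotopy class contains a $\rho$-shortest loop $c$. Away from the seams, $c$ is a hyperbolic geodesic.

Call a subarc of $c$ an *excursion* in $Y_i$ if its ends lie on seams and its interior lies in the interior of $Y_i$. Closed discs and horoballs are convex. Hence a lift of an excursion to the universal cover of $M_i$ joins two *distinct* lifts of holes, and its length is at least $\delta_i$.

If $c$ meets the interiors of both $Y_1$ and $Y_2$, it has an excursion in each. Its length is then at least $\delta_1+\delta_2\ge L$.

Otherwise $c\subset Y_i$ for some $i$. If $c$ is essential in $M_i$, its length is at least $L$. Suppose it is not.

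In case 1, $c$ lifts to a closed curve in $\mathbb H^2$. This curve is not a geodesic, so it touches a lifted disc. If it touches two of them, its length is at least $2\delta_i\ge L$. If it touches only one, it has no excursion, so $c$ lies in a seam. Being essential in $Z$, it winds around that seam and has length at least $L$.

In case 2, $Y_i$ is a deformation retract of $M_i$. Since $c$ is essential in $Z$, it must be homotopic in $Y_i$ to a nonzero power of a seam. Normalize the corresponding horoball to be $\{\operatorname{Im}z>1\}$. A lift of $c$ joins some $z$ to $z+kL$, with $k$ a nonzero integer, inside $\{\operatorname{Im}z\le1\}$. Its length is at least $L$. ∎

**Proposition 5.** *Let $L\ge30$.*

*(a) Suppose $\operatorname{sys}(g_1),\operatorname{sys}(g_2)\ge L$. If $m=1$, or if $m$ is an integer with*
$$1\le m\le\min(g_1,g_2)\,L^{-2}e^{-L/2},$$
*then $\operatorname{sys}(g_1+g_2+m-1)\ge L$.*

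*(b) Suppose $n\ge1$, $\operatorname{sys}(g_1,n)\ge L$ and $\operatorname{sys}(g_2)\ge L$. Then $\operatorname{sys}(g_1+g_2,n-1)\ge L$.*

*Proof.* Let $M_1,M_2$ be surfaces realizing the hypotheses.

(a) Put $R=L/2+2r$, so that $R\le L$. Choose in $M_i$ a maximal set of points at mutual distance at least $R$. The balls of radius $R$ about these points cover $M_i$. By (2), each has area at most
$$2\pi(\cosh R-1)\le\pi L^2e^{L/2}.$$
Since $M_i$ has area $4\pi(g_i-1)$, there are at least $m$ points. Take $m$ of them as centres of holes. Distinct lifts of the centres are at distance at least $R$; for lifts of the same centre this holds because the systole is at least $L$. The separation is therefore at least $R-2r=L/2$, and Lemma 4 applies.

(b) A single disc in $M_2$ has separation $\delta_2\ge L-2r\ge L/2$. Fix a cusp of $M_1$, and consider the horoballs over it whose boundaries have length $L$ modulo their stabilizers. Take two of them, at signed distance $\delta$. Normalize them to be $\{\operatorname{Im}z>1\}$ and the horoball at $0$ of Euclidean diameter $e^{-\delta}$. Their stabilizers are generated by
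$$\begin{pmatrix}1&L\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\Le^\delta&1\end{pmatrix}.$$
The product is hyperbolic with trace $2+L^2e^\delta$, which must be at least $2\cosh(L/2)$. Since $L\ge30$,
$$e^\delta\ge4L^{-2}\sinh^2(L/4)\ge L^2\ge e^{2r}.$$
So this cusp gives a hole with separation $\delta_1\ge2r$, and Lemma 4 applies. ∎

## 3. The arithmetic pieces

This is the construction of [6, 8], applied to a particular order. The facts about quaternion algebras are in [19, Chapters 13, 28, 38, 39].

Let $\mathcal O$ be a maximal order in the quaternion division algebra over $\mathbb Q$ ramified exactly at $2$ and $3$. Its group $\mathcal O^1$ of elements of reduced norm one embeds in $\mathrm{SL}_2(\mathbb R)$. The Fuchsian group $\Gamma=\mathcal O^1/\{\pm1\}$ is cocompact, has integer traces, and has coarea $2\pi/3$.

For $N\ge3$, let $\Gamma(N)\triangleleft\Gamma$ be the image of $\mathcal O^1\cap(1+N\mathcal O)$. If $\gamma=1+Nx\neq1$ has norm one, then $\operatorname{tr}x=-N\operatorname{nrd}x$. Thus
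$$\operatorname{tr}\gamma=2-N^2\operatorname{nrd}x.\tag{3}$$
Since $\operatorname{nrd}x$ is a nonzero integer, $|\operatorname{tr}\gamma|\ge N^2-2$. So $X_N=\Gamma(N)\backslash\mathbb H^2$ is a closed hyperbolic surface with
$$\operatorname{sys}(X_N)\ge\ell_N:=4\operatorname{arccosh}(N/2)=4\log N-O(N^{-2}).\tag{4}$$
Note that $\ell_N<4\log N$.

By strong approximation, $2[\Gamma:\Gamma(N)]$ is the product of the local indices. At a prime power $q^e$ exactly dividing $N$, the local index is $q^{3e}(1-q^{-2})$ if $q\ge5$, and $q^{3e}(1+q^{-1})$ if $q\in\{2,3\}$. Writing $g_N$ for the genus of $X_N$, we obtain
$$\frac{N^3}4\le[\Gamma:\Gamma(N)]=6(g_N-1)\le N^3.\tag{5}$$
For a prime $p\ge5$,
$$g_p=1+\frac{p^3-p}{12}.\tag{6}$$

*Remark.* The preprint [5] announces that $\operatorname{sys}(X)\le\frac43\log\operatorname{area}(X)$ in large genus. We do not use this, and it cannot hold as stated. For $N=35^k$, the area of $X_N$ is $\frac{384\pi}{1225}N^3<0.99N^3$, while $\operatorname{sys}(X_N)\ge4\log N-o(1)$.

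## 4. Proof of Theorem 1

We use the following refinement of Hua's theorem on nine prime cubes.

**Theorem (Lü–Xu [14]).** *For every $\varepsilon>0$, every sufficiently large odd integer $\nu$ can be written as $\nu=p_1^3+\dots+p_9^3$ with primes satisfying*
$$|p_i-(\nu/9)^{1/3}|\le\nu^{1/3-1/198+\varepsilon}.$$

Any power saving would suffice. The version with thirteen primes, due to Wei–Wooley [20], would change only the additive constant in Theorem 1.

Let $g$ be large. Put $H=g^{1/3}/(\log g)^3$ and define $P>1$ by
$$\tfrac34(P^3-P)=g-H.$$
Then $P^3\sim\frac43g$. Choose an odd integer $\nu$ with $|\nu-9P^3|\le1$. For an absolute constant $\eta\in(0,1)$, there are primes $p_1,\dots,p_9$ with
$$\sum p_i^3=\nu,\qquad p_i=P+O(P^{1-\eta}).$$
By (6), the integer $E=g-\sum g_{p_i}$ satisfies
$$E=g-9-\frac{\nu-\sum p_i}{12}=H+O(P^{1-\eta}).$$
Hence $0\le E\le2H$ for large $g$.

Put $L=\min_i\ell_{p_i}=4\log P+o(1)$. Each $X_{p_i}$ has systole at least $L$. Seven applications of Proposition 5(a) with $m=1$ give
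$$\operatorname{sys}(h)\ge L,\qquad h=g_{p_2}+\dots+g_{p_9}.$$
Now
$$\min(g_{p_1},h)\,L^{-2}e^{-L/2}\gg\frac P{(\log P)^2},\qquad E+1\ll\frac P{(\log P)^3}.$$
So Proposition 5(a) applies to the genera $g_{p_1}$ and $h$ with $m=E+1$. The resulting genus is $g_{p_1}+h+E=g$. Therefore
$$\operatorname{sys}(g)\ge L=\tfrac43\log\left(\tfrac43g\right)+o(1).\qquad∎$$

## 5. Proof of Theorem 2

Uniformization would destroy equalities between lengths. We therefore use Theorem 1 to produce a complementary surface, and glue along geodesics. The first step follows the approach of [17]. For related cutting and pasting, see [2].

It suffices to treat large $g$. Put $P=(g/2)^{1/3}$.

**Step 1: a piece with many systoles.** By the prime geodesic theorem [10, Chapter 10], the number of primitive hyperbolic conjugacy classes of $\Gamma$ of length at most $t$ is asymptotic to $e^t/t$. Hence $\gg P^2/\log P$ of these classes have absolute trace in $(P/2,P]$. Traces are integers, so some integer $N\in(P/2,P]$ is the absolute trace of $\gg P/\log P$ classes.

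Let $\mathcal A$ be the set of axes of primitive elements of $\Gamma$ of absolute trace $N$. Let $k$ be the number of $\Gamma$-orbits in $\mathcal A$. Each axis carries exactly two primitive hyperbolic elements, so $k\gg P/\log P$.

If $\gamma\in\mathcal O^1$ has trace $N$, then $-\gamma^2=1-N\gamma$. So $\gamma^2$ defines an element of $\Gamma(N)$, of translation length $\ell:=\ell_N$. By (4), $\operatorname{sys}(X_N)=\ell$, and every axis in $\mathcal A$ projects to a systole.

The stabilizer in $\Gamma$ of such an axis contains $\langle\gamma\rangle$ with index at most two, where $\gamma$ is a primitive element with that axis. Its image in $\Gamma/\Gamma(N)$ thus has order at most four. By (5), the set $\mathcal S$ of systoles obtained from $\mathcal A$ satisfies
$$|\mathcal S|\ge\tfrac14k\,[\Gamma:\Gamma(N)]\ge kN^3/16.$$

**Step 2: a systole to cut along.** Systoles on a closed surface are simple, and two of them meet at most once. So the separating systoles are pairwise disjoint, and there are at most $3g_N-3$ of them. Since $k\to\infty$, some $\alpha\in\mathcal S$ is nonseparating.

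We claim that $\alpha$ meets only $O(k\ell^2)$ members of $\mathcal S$. Lift $\alpha$ to a segment $I$ of length $\ell$. Choose one axis from each orbit in $\mathcal A$, and on the $j$-th choose a segment $I_j$ of length $\ell/2$. This is a fundamental segment for the primitive translation along that axis.

Each member of $\mathcal S$ meeting $\alpha$ is then determined by a pair $(j,\sigma)$ with $\sigma\in\Gamma$ and $\sigma I_j\cap I\ne\emptyset$. Since $\Gamma$ is a fixed cocompact group, only $O(1)$ of its elements can move a given segment of length at most one to meet another such segment. Subdividing $I$ and the $I_j$ proves the claim.

Thus the number of systoles of $X_N$ disjoint from $\alpha$ is at least
$$kN^3/16-O(k\ell^2)\gg P^4/\log P\gg g^{4/3}/\log g.\tag{7}$$

**Step 3: completing the genus.** Put $h=g+1-g_N$. By (5), $h\ge g/2$, so Theorem 1 gives
$$\operatorname{sys}(h)>\tfrac43\log(g/2)>\ell.$$
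The systole is continuous on the connected moduli space of genus $h$ and has infimum zero. So some closed surface $M$ of genus $h$ has systole exactly $\ell$. Let $\beta$ be a systole of $M$.

Cut $X_N$ along $\alpha$ and $M$ along $\beta$. Glue the two copies of $\alpha$ to the two copies of $\beta$, isometrically and compatibly with the orientations. The result $Z$ is a smooth closed hyperbolic surface. It is connected because $\alpha$ is nonseparating, and its genus is $g_N+h-1=g$.

We check that $\operatorname{sys}(Z)=\ell$. A closed geodesic that crosses no seam comes from $X_N$ or $M$, so has length at least $\ell$. A closed geodesic that crosses a seam contains an arc of $X_N$ from $\alpha$ to $\alpha$ and an arc of $M$ from $\beta$ to $\beta$.

Close either arc by the shorter segment of the corresponding systole, which has length at most $\ell/2$. The resulting loop is noncontractible in $X_N$ or $M$, because distinct geodesics of $\mathbb H^2$ meet at most once. So each of the two arcs has length at least $\ell/2$, and the closed geodesic has length at least $\ell$.

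All geodesics counted in (7) are therefore systoles of $Z$. ∎

## 6. Proof of Theorem 3

For a large prime $p$, let $W_p$ be the quotient of $\mathbb H^2$ by the principal congruence subgroup of level $p$ in $\mathrm{PSL}_2(\mathbb Z)$. It has positive genus, $n_p=(p^2-1)/2$ cusps, and area $\pi pn_p/3$. Computation (3), applied to its hyperbolic elements, gives $\operatorname{sys}(W_p)\ge\ell_p$.

**Lemma 6.** *Let $p$ be a sufficiently large prime and let $\nu\ge2$ be even. There is a hyperbolic surface with exactly $\nu$ cusps, genus at most $(p\nu+p^3)/12$, and systole at least $\ell_p-5$. If $\nu\ge n_p$, its systole is at least $\ell_p$.*

*Proof.* Suppose first that $\nu\ge n_p$, and put $d=\lceil\nu/(2n_p)\rceil$. A connected unramified cover of degree $d$ of the compactification of $W_p$ gives a cover of $W_p$ with $dn_p$ cusps. The integer $b=2dn_p-\nu$ is even and lies in $[0,dn_p]$. Take a further connected double cover, branched at exactly $b$ cusps and nowhere else.

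This surface has $\nu$ cusps and covers $W_p$, so its systole is at least $\ell_p$. By Gauss–Bonnet, its genus is at most $dpn_p/6\le(p\nu+p^3)/12$.

Now suppose $\nu<n_p$. We fill in all but $\nu$ cusps of $W_p$, using a quantitative version of Brooks' comparison [7]. The genus remains at most $p^3/24$.

The translates of $\{\operatorname{Im}z>2\}$ under $\mathrm{PSL}_2(\mathbb Z)$ give cusp neighbourhoods in $W_p$ with disjoint closures. Their boundary length is $2\pi f$, where $f=p/(4\pi)$. Put $\kappa=(1-f^{-2})^{1/2}$. Replace each unwanted neighbourhood by the disc of curvature $-\kappa^2$ with metric
$$dt^2+\kappa^{-2}\sinh^2(\kappa t)\,d\theta^2,\qquad 0\le t\le t_0,\quad\cosh(\kappa t_0)=f.$$
Just outside this cap, the metric is $dt^2+f^2e^{2(t-t_0)}d\theta^2$. Call the resulting Riemann surface $Z$ and its metric $\rho$.

In a conformal cylinder coordinate, the logarithms of the two densities agree to first order at the seam. Their second derivatives there are $\kappa^2f^2$ for the cap and $f^2$ for the exterior. So the cap metric, continued slightly past the seam, lies below $\rho$. Ahlfors' lemma applies to $\kappa\rho$ and gives $\rho_Z\ge\kappa\rho$.

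Let $c$ be a closed geodesic for $\rho_Z$. By analyticity, it meets the seams finitely many times. Consider a passage of $c$ through a cap, with endpoints at distance $a\le\pi f$ along the seam. Its $\rho$-length is at least
$$\frac2\kappa\operatorname{arcsinh}\Big(\kappa f\sin\frac a{2f}\Big)\ge2\operatorname{arcsinh}\frac{\lambda a}2,\qquad\lambda=\frac{\sin(a/2f)}{a/2f}\in[2/\pi,1].$$
In the removed cusp neighbourhood, the same endpoints are joined by a geodesic of length $u=2\operatorname{arcsinh}(a/2)$.

- If $a\le\sqrt p$, concavity shows that the passage has length at least $\lambda u=(1-O(1/p))u$.
- If $a>\sqrt p$, it has length at least $u+2\log\lambda\ge u-1$, and $u\ge\log p$.

In both cases its length is at least $(1-1/\log p)u$.

Replace every passage by the corresponding geodesic. This gives a loop in $W_p$ that becomes homotopic to $c$ when the unwanted cusps are filled in. That loop is thus essential in $W_p$, and has length at least $\ell_p$. Hence, for large $p$,
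$$\operatorname{length}_{\rho_Z}(c)\ge\kappa\,(1-1/\log p)\,\ell_p\ge\ell_p-5.\qquad∎$$

*Proof of Theorem 3.* Suppose that $p$ is a large prime with
$$g\ge pn/12+3p^3.\tag{8}$$
Choose $j\in\{1,2\}$ so that $\nu=n+j$ is even. The surface of Lemma 6 has genus $g'\le pn/12+p^3$, so $g-g'\ge2p^3$. Write $g-g'$ as a sum of $j$ integers, each at least $p^3$. By Theorem 1, each is the genus of a closed surface with systole at least $4\log p>\ell_p$. Applying Proposition 5(b) $j$ times gives
$$\operatorname{sys}(g,n)\ge\ell_p-5,\qquad\text{and}\qquad\operatorname{sys}(g,n)\ge\ell_p\ \text{ if }n\ge n_p.\tag{9}$$

(a) Put $x=\min\{g^{1/3},g/n\}$. We must show that $\operatorname{sys}(g,n)\ge4\log x-C$. For bounded $x$ this holds by enlarging $C$. For large $x$, choose a prime $p\in[x/4,x/2]$. Then (8) holds, and (9) gives the claim.

(b) Put $y=12g/n$. The hypotheses say that $y\to\infty$ and $y^3=o(g)$. By the prime number theorem, there is a prime $p\sim y$ with $p\le y(1-3y^3/g)$. Then
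$$pn/12=pg/y\le g-3p^3,$$
so (8) holds. Also $n=12g/y\ge y^2\ge n_p$ eventually. By (9), $\operatorname{sys}(g,n)\ge4\log y-o(1)$. Finally, (1) gives $\operatorname{sys}(g,n)\le4\log(y+6)=4\log y+o(1)$. ∎
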